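\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}_m}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{td}

\title{Counting points on a curve with a power on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C_1,C_2\subseteq\G^N(\C)$ be irreducible curves of degree at most $d$, where $C_1$ is not a coset and $C_1C_2$ lies in no coset of dimension $2$. We count the $x\in C_1$ for which some positive integer $n$ satisfies $x^n\in C_2$ and $[n]C_1\nsubseteq C_2$. When one of the curves is not defined over $\Qb$, Boxall showed that their number is finite. We show that it is at most $(2d)^\kappa$, with $\kappa$ an absolute constant. For arbitrary curves we obtain the same bound in each range $T\leq n\leq 2T$, and an effective bound for the total which depends only on $d$. Over a number field, we bound the total polynomially in $d$, the heights of the curves and the degree of the field, and we determine the points effectively when neither curve is a coset.
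\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a conjecture which grew out of a question of Levin. Given irreducible closed curves $C_1,C_2\subseteq\G^N(\C)$, with $N\geq3$, put $\mathcal N=\{n\in\mathbb N:[n]C_1\subseteq C_2\}$, where $\mathbb N=\{1,2,\dots\}$ and $[n]x=x^n$. For $I\subseteq\mathbb R$ put
$$S(I)=\bigcup_{n\in(I\cap\mathbb N)\setminus\mathcal N}\{x\in C_1:x^n\in C_2\},\qquad S=S(\mathbb N).$$

\begin{conj}\label{conj}
If $C_1$ lies in no algebraic subgroup of dimension one, and $C_1\cup C_2$ lies in none of dimension two, then $S$ is finite.
\end{conj}

This is a consequence of the Zilber--Pink conjecture (see \cite{Z}). The main theorem of Boxall's paper \cite{B} establishes it when one of the curves is not defined over $\Qb$. That proof gives no bound for $|S|$. We give one which is polynomial in the degrees and depends on nothing else, and we also treat curves defined over $\Qb$.

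A \emph{coset} is a translate of a subtorus, and $C_1C_2=\{xy:x\in C_1,\ y\in C_2\}$. We write $h$ for the absolute logarithmic Weil height. For a variety $X$ over $\Qb$ in a torus, the essential minimum $\mu(X)$ is the infimum of those $B$ for which the points of height at most $B$ are dense in $X$. We measure the height of $X$ by $H(X)=1+\mu(X)$.

\begin{thm}\label{main}
There are an effective absolute constant $\kappa$ and a computable function $\Psi$ with the following property. Let $C_1,C_2\subseteq\G^N(\C)$, with $N\geq3$, be irreducible closed curves of degree at most $d$. Suppose $C_1$ is not a coset and $C_1C_2$ lies in no coset of dimension two.
\begin{enumerate}
\item For every $T\geq1$, $|S([T,2T])|\leq(2d)^\kappa$.
\item If one of the curves is not defined over $\Qb$ then $|S|\leq(2d)^\kappa$.
\item If both are defined over a number field $K$ then $|S|\leq(2d)^\kappa\big([K:\Q]H(C_1)+\log H(C_2)\big)$.
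\item In all cases, $|S|\leq\Psi(d)$.
\end{enumerate}
\end{thm}

The two hypotheses cannot be weakened to those of Conjecture \ref{conj}. If $C_1=\G\times\{(2,3)\}$ and $C_2$ is a general line through $(1,2^n,3^n)$ then $|S(\{n\})|\geq n$. If $C_1=\{(t,1-t,2)\}$ and $C_2=\{(1,t,2^n)\}$ then $|S(\{n\})|=n-1$. Finiteness is easy in the excluded cases, and so Theorem \ref{main} implies all of Conjecture \ref{conj} (Proposition \ref{implies}). Interpolation gives pairs with $|S(\{n\})|\geq d$, so some power of $d$ is needed. I expect the bound in (2) to hold for curves over $\Qb$ as well, but I have not been able to prove this.

Over a number field the points can be found.

\begin{thm}\label{effective}
In Theorem \ref{main}, suppose that $C_2$ is not a coset and that both curves are defined over a number field $K$. Let $x\in C_1$ and $x^n\in C_2$, with $n\geq(2d)^\kappa$. Then
$$[K(x):K]\leq(2d)^\kappa\quad\text{and}\quad \max_ih(x_i)\leq(2d)^\kappa\big(H(C_1)+H(C_2)/n\big).$$
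If $x$ is not torsion then $\log n\leq(2d)^\kappa\big([K:\Q]H(C_1)+\log H(C_2)\big)$.
\end{thm}

Bays and Habegger \cite{BH} proved finiteness for a curve $C_1=C_2$ over $\Qb$ having a conjugate which meets the unit torus in a finite set. Amoroso, Masser and Zannier \cite{AMZ} proved that $S$ has bounded height. The abelian analogue of Conjecture \ref{conj} was settled by Barroero, Dill and K\"uhne \cite{BDK}; see also Smith \cite{Sm} and the preprint \cite{O} on the abelian Zilber--Pink conjecture. Dill and Ottolini \cite{DO} report two recently announced proofs of the Zilber--Pink conjecture for mixed Shimura varieties, at least one of them effective. I have not seen those proofs and do not use them. They would give Conjecture \ref{conj} and, through fibre powers, presumably a statement like Theorem \ref{main}(4). The main point here is therefore the polynomial dependence on $d$ in the other statements. I know of no way to obtain it from the Zilber--Pink conjecture, since the dimension of the relevant fibre power grows with $d$.

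We use the method of Vojta and Faltings \cite{F}. Applying it to an arithmetically small section, so that it reaches points of bounded height, is an idea found in \cite{BDK} and \cite{O}. The latter also has a descent through varieties with bounded fields of definition, like the one we use for (4). The chief new ingredient is Proposition \ref{centre}: the essential minimum of the surface $\{x^n/y:x\in C_1,\ y\in C_2\}$ controls the heights of both curves, up to translation and with polynomial loss. This is what removes the heights from (1). For (2) we combine (1) with a differential argument. It rests on Ax's method \cite{A}, uses a transcendental exponent as in \cite{BKW} and \cite{B}, and counts in the manner of Hrushovski and Pillay \cite{HP}.

Section 2 collects known results and reduces the problem to $N=3$. Section 3 proves two height inequalities on products of varieties. Section 4 studies the surface just mentioned, and Section 5 contains the proofs of the two theorems.

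\section{Heights, cosets and zero estimates}

We first fix conventions. Varieties are geometrically irreducible and closed in a torus $\G^M\subseteq\mathbb P^M$, and images are replaced by their closures. For a point we put $h(x)=h(1:x)$. For a polynomial, $h(F)$ is the projective height of its coefficients. Absolute values on a number field $L$ extend the usual ones on $\Q$, and sums $\sum_v$ over places carry the weights $[L_v:\Q_v]/[L:\Q]$.

Each occurrence of $P$ stands for $(2d)^c$, where $c$ is a large enough effective constant depending only on the dimensions of the tori involved. We write $A\lesssim B$ for $A\leq PB$. Once we have projected away from $\G^N$, these dimensions will be absolutely bounded, except in the proof of Theorem \ref{main}(4). A homomorphism of tori is \emph{small} if its exponents are $\lesssim1$ in absolute value. It then multiplies degrees, heights and essential minima by at most $P$. Note that $\mu([n]X)=n\mu(X)$.

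Let $\hh(F)$ be the sum over $v$ of the logarithmic Mahler measure of $F$ (for $v$ infinite) or its logarithmic Gauss norm (for $v$ finite). It is non-negative and additive on products, and $|\hh(F)-h(F)|\leq c\deg F$.

\begin{fact}\label{heights}
Let $X\subseteq\G^M$ be a variety over a number field $L$.
\begin{enumerate}
\item If $X$ is a hypersurface with irreducible equation $F$ then $\mu(X)\leq\hh(F)/\deg F\leq M\mu(X)$.
\item If $\mu(X)>0$ then there are $k\in\mathbb N$, a polynomial $f$ over $L$ which is non-zero on $X$, and $A_v>0$, almost all equal to $1$, such that $|f(z)|_v\leq A_v\max_i(1,|z_i|_v)^k$ on $X(\C_v)$ and $\sum_v\log A_v\leq-k\mu(X)/(M+2)$.
\item If $X\subseteq\G^2$ is a curve of degree $\lesssim1$, and not a coset, then $\mu(X)\gtrsim1$.
\item Any $\rho$ linear forms over $\Qb$ of height at most $B$, in $\nu\geq2\rho$ variables, have a non-trivial common zero of projective height at most $B+\log\nu+1$.
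\end{enumerate}
\end{fact}

Part (1) is Zhang's theorem on successive minima for a hypersurface (see \cite{Zh1,DP}). Part (2) is the usual consequence of that theorem, the arithmetic Hilbert--Samuel formula and Minkowski's theorem \cite{Zh1,Zh2}. Part (3) is contained in \cite{AD}, and (4) is the absolute Siegel lemma (see \cite{DP}).

A \emph{puncture} of a curve $C$ is a point $p$ of its smooth complete model $\overline C$ at which the vector $u_p$ of orders of the coordinates is non-zero. The entries of $u_p$ are at most $\deg C$ in absolute value. A character $\chi$ whose exponent vector is orthogonal to $u_p$ has a finite non-zero value $\chi(p)$. Let $\Lambda(C)$ be the span of the $u_p$. A character is constant on $C$ exactly when it is orthogonal to $\Lambda(C)$, so $\Lambda(C)$ is the direction of the smallest coset containing $C$. Taking residues shows that $\Lambda(C)$ is also spanned, over $\C$, by the logarithmic tangent lines $\tau(x)$ at general points $x\in C$.

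\begin{lem}\label{curves}
Let $C\subseteq\G^M$ be a curve over $\Qb$ of degree $\lesssim1$, and let $\chi$ be a small character.
\begin{enumerate}
\item If a polynomial $G$ of degree $\lesssim1$ is non-zero on $C$ then its zeros on $C$ have height $\lesssim H(C)+h(G)$. In particular, if $\chi$ is non-constant on $C$ then $h(x)\lesssim H(C)+h(\chi(x))$ on $C(\Qb)$.
\item If $p$ is a puncture and $\chi\perp u_p$ then $h(\chi(p))\lesssim H(C)$.
\item If $C$ is not a coset then $h(a)\lesssim H(C)+H(aC)$ for all $a\in\G^M(\Qb)$.
\end{enumerate}
\end{lem}

\proof Part (1) is the arithmetic B\'ezout inequality combined with Zhang's theorem. For (2), let $z$ be a coordinate, or the inverse of one, vanishing at $p$. Let $F$ be the irreducible relation between $\chi$ and $z$. Then $h(F)\lesssim H(C)$ by Fact \ref{heights}(1), and $\chi(p)$ is a root of the non-zero polynomial $F(\cdot,0)$.

For (3), first let $M=2$ and let $F$ be the equation of $C$. Its support is not collinear, and $aC$ has equation $F(a^{-1}z)$. Comparing coefficients bounds the heights of two independent small characters at $a$. For general $M$, apply this to the small homomorphisms to $\G^2$ under which $\Lambda(C)$ has image of dimension two. Boundedly many of these together have finite kernel. \endproof

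The following is the rank one case of R\'emond's quantitative Mordell--Lang theorem \cite{R}.

\begin{thm}\label{Remond}
Let $C\subseteq\G^N(\C)$ be a curve of degree $\lesssim1$ which is not a coset, and let $y\in\G^N(\C)$. The number of $x\in C$ having a positive power equal to $y$ is $\lesssim1$.
\end{thm}

Projecting to two suitable coordinates shows that the bound is independent of $N$. It passes from $\Qb$ to $\C$ because, once the exponents are fixed, the existence of a counterexample is a first-order statement about an algebraically closed field.

\begin{defn}
A pair $(C_1,C_2)$ is \emph{admissible} if $\dim\Lambda(C_i)\geq2$ for $i=1,2$ and $\dim(\Lambda(C_1)+\Lambda(C_2))\geq3$.
\end{defn}

\begin{lem}\label{reduce}
Under the hypotheses of Theorem \ref{main}, $|S(\{n\})|\leq nd^2$ for each $n$. If $C_2$ is a coset then $|S|\leq(2d)^c$, with $c$ absolute. Otherwise there is a homomorphism $\pi:\G^N\to\G^3$, involving at most four coordinates and with exponents in $\{0,\dots,7\}$, such that $(\pi(C_1),\pi(C_2))$ is admissible.
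\end{lem}

\proof The first claim follows from B\'ezout's theorem, as $C_2$ is cut out by polynomials of degree at most $d$.

If $C_2$ is a coset, choose a plane $\Lambda_1\subseteq\Lambda(C_1)$ not containing $\Lambda(C_2)$. Project to three coordinates which are independent on $\Lambda_1+\Lambda(C_2)$, and then divide by the direction of $C_2$. The image of $C_2$ is a point and that of $C_1$ is a curve which is not a coset, so Theorem \ref{Remond} applies.

Otherwise choose distinct planes $\Lambda_i\subseteq\Lambda(C_i)$, and three or four coordinates giving an isomorphism on $\Lambda_1+\Lambda_2$. A linear map from this space to $\Q^3$ is onto, and injective on both planes, provided a certain non-zero polynomial of degree $7$ does not vanish at its entries. \endproof

\begin{prop}\label{implies}
Theorem \ref{main} implies Conjecture \ref{conj}.
\end{prop}

\proof In each excluded case it is enough to show that $[n]C_1$ meets $C_2$ for only finitely many $n$. Suppose $C_1$ is a coset of a subtorus $G$. Its image $a$ modulo $G$ is not torsion. If infinitely many powers of $a$ lie in the image of $C_2$, then that image lies in an algebraic subgroup of dimension one, by Liardet's theorem (see \cite[Corollary 2.4]{B}). Then $C_1\cup C_2$ lies in an algebraic subgroup of dimension two, contrary to assumption.

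Suppose instead that both curves lie in cosets of a subtorus $G$ of dimension two, with images $a_1,a_2$ modulo $G$. If $a_1^n=a_2$ for two values of $n$ then $a_1$ and $a_2$ are torsion, and we reach the same contradiction. \endproof

Finally we recall two zero estimates. Let $\Phi\neq0$ be a polynomial over a number field $L$ in blocks of variables $t_1,\dots,t_r$, of degree at most $\delta_j$ in $t_j$. Its index at a point is the least value of $\sum_j|\alpha_j|/\delta_j$ over the multi-indices $\alpha$ of its non-zero Taylor coefficients there.

\begin{thm}\label{zero}
Let $0<\epsilon\leq1$ and $Q=(2/\epsilon)^c$, with $c$ effective and large enough in terms of the number of variables. Suppose $\delta_j\geq Q\delta_{j+1}$ for $j<r$, and let $Z$ be the set of points where $\Phi$ has index at least $\epsilon$.
\begin{enumerate}
\item Each point of $Z$ is a zero of some non-zero $G\in L[t_j]$, for some $j$, with $\deg G\leq Q$ and $\delta_jh(G)\leq Q(h(\Phi)+\delta_1)$.
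\item If there are two blocks, each of one variable, then $Z$ is covered by $Q$ lines parallel to the axes.
\end{enumerate}
\end{thm}

Part (1) is Faltings' product theorem in Evertse's explicit form \cite{E}. One obtains $G$ from the Chow form of the union of the conjugates of a proper factor. (For $r=1$, take a power of $\Phi$ and add a dummy block.) Part (2) follows from Dyson's lemma \cite{Bo}: if $m$ points of $Z$ have distinct first coordinates and distinct second coordinates then $m\epsilon^2/2\leq1+m\delta_2/\delta_1$.

\section{Vojta's method on a product of varieties}

Throughout this section $X=X_1\times\dots\times X_r\subseteq\G^M$, where each $X_j$ has degree at most $d$, is defined over a number field $L$, and may be a point. We fix positive integer weights $e_j$, let $[e]=[e_1]\times\dots\times[e_r]$, and put
$$\Pi=\prod_je_j^{\dim X_j},\qquad U=\sum_je_jH(X_j),\qquad U(\xi)=U+\sum_je_jh(\xi_j)$$
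for $\xi\in X(\Qb)$. Positive numbers are \emph{$Q$-separated} if, of any two, one is at least $Q$ times the other. A Laurent monomial has \emph{size} at most $k$ if its exponents in the $j$th block are at most $ke_j$ in absolute value.

\begin{defn}
A point $\xi\in X(\Qb)$ is \emph{$Q$-exceptional} if, for some $j$, there is a polynomial $G$ over $L$ which vanishes at $\xi_j$ but not on $X_j$, with $\deg G\leq Q$ and $e_jh(G)\leq QU$. A set of such points is \emph{$Q$-thin} provided that, in the case where $X$ is a product of two curves, it lies in $Q$ fibres of the two projections.
\end{defn}

\begin{lem}\label{jets}
Let $0<\sigma\leq1$ and $Q=(2d/\sigma)^c$, with $c$ large enough in terms of $M$. Suppose the weights are $Q$-separated. Let $\mathcal M$ be a finite set of monomials of size at most $k\in\mathbb N$. Let $f_0,\dots,f_l\in L[X]$, not all zero, satisfy
$$|f_i|_v\leq A_v\max_{\mathbf m\in\mathcal M}|\mathbf m|_v\quad\text{on }X(\C_v),$$
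where almost all $A_v$ are $1$ and $A=\sum_v\log A_v\lesssim kU$. Then for each $\xi$ outside a $Q$-thin set there is $a\in\mathbb P^l(\Qb)$ such that
$$h(a)\leq A+h\big((\mathbf m(\xi))_{\mathbf m\in\mathcal M}\big)+\sigma kU(\xi),$$
and such that every relation $\sum g_if_i=0$ in $\Qb[X]$ gives $\sum g_i(\xi)a_i=0$.
\end{lem}

\proof Choose a transcendence basis $t_j$ of $L(X_j)$ among the coordinates. For each coordinate $z$ of $X_j$, let $F_z(t_j,Z)$ be its irreducible equation over $L[t_j]$, with one coefficient equal to $1$. It has degree at most $d$ and height $\lesssim H(X_j)$. The points at which some $\partial F_z/\partial Z$ vanishes form a thin set, which we discard. At any other point $\xi$, the variety $X$ is smooth and $t-t(\xi)$ is a system of local parameters. Give a multi-index $\alpha$ the weight $\sum|\alpha_j|/(ke_j)$, and let $\epsilon=(\sigma/2d)^{c'}$, with $c'$ to be chosen.

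Step 1: We discard the points at which all Taylor coefficients of weight less than $\epsilon$ vanish, for all the $f_i$. Say $f_0\neq0$. Let $D_j\in L[t_j]$ be the product of the leading and constant coefficients of the $F_z$ in the $j$th block. The usual bound for the roots of a polynomial gives
$$|D_j|_v,\ |D_jz^{\pm1}|_v\leq B_{j,v}\max(1,|t_j|_v)^{Md},\qquad\sum_v\log B_{j,v}\lesssim H(X_j).$$
Hence $g=f_0\prod_jD_j^{Mke_j}$ satisfies
$$|g|_v\leq A_v\prod_j\big(B_{j,v}\max(1,|t_j|_v)^{Md}\big)^{Mke_j}.$$
The coefficients of the characteristic polynomial of $g$ over $L(t)$ are therefore locally bounded, so they are polynomials. In particular the norm $\Phi$ of $g$ is a non-zero element of $L[t]$. As $[L(X):L(t)]\leq d^r$, the same bound gives $\deg_{t_j}\Phi\leq Pke_j$ and $h(\Phi)\lesssim kU$.

The function $\Phi/g$ is integral over $L[t]$, so it is regular at the smooth point $\xi$. At the points in question $\Phi$ thus has index at least $\epsilon/P$. By Theorem \ref{zero} they form a thin set.

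Step 2: At a remaining point, choose $\alpha$ of least weight such that the vector $a$ of $\alpha$th Taylor coefficients of the $f_i$ is non-zero. Then $|\alpha_j|\leq\epsilon ke_j$. The statement about relations follows from the minimality of $\alpha$.

To estimate $a$, substitute $t_j=t_j(\xi)+s$ and $Z=z(\xi)(1+Y)$ in $F_z=0$. The equation becomes
$$Y=\sum_{2|\beta|+i\geq2}b_{\beta,i}s^\beta Y^i,$$
where the tuple of all the coefficients for the $j$th block has height $\lesssim H(X_j)+h(\xi_j)$. Let $\theta=\sigma/(4M)$. Put $\lambda_{j,v}=1/\max(1,|b_{\beta,i}|_v)$ for finite $v$, and $\lambda_{j,v}=\theta/(1+\sum|b_{\beta,i}|_v)$ for infinite $v$.

After scaling $Y$ by $\lambda_{j,v}$ and $s$ by $\lambda_{j,v}^2$, the coefficients are integral if $v$ is finite, and their absolute values sum to at most $1$ if $v$ is infinite. By iteration, the same holds for the power series solution. So $Y$ converges, with $|Y|_v<\lambda_{j,v}$, for $|s|_v<\lambda_{j,v}^2$. On the product of these polydiscs, each $\mathbf m\in\mathcal M$ satisfies $|\mathbf m/\mathbf m(\xi)|_v=1$ if $v$ is finite, and $|\mathbf m/\mathbf m(\xi)|_v\leq\exp(2\theta MkU)$ otherwise. Summing Cauchy's inequality over $v$ gives
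$$h(a)\leq A+h\big((\mathbf m(\xi))\big)+\tfrac12\sigma kU+P\sum_j|\alpha_j|\big(H(X_j)+h(\xi_j)+\log(1/\theta)\big).$$
For $c'$ large enough the last term is at most $\frac12\sigma kU(\xi)$. \endproof

Now let $\psi:\G^M\to\G^{M'}$, with $M'\leq M$, be a homomorphism with exponents in $\{0,\pm1\}$, and put $w=\psi\circ[e]$.

\begin{prop}\label{small}
With $\sigma$ and $Q$ as above, suppose the weights are $Q$-separated. Outside a $Q$-thin set,
$$\mu(w(X))\leq(M+2)\big(h(w(\xi))+\sigma U(\xi)\big).$$
\end{prop}

\proof We may assume $\mu(w(X))>0$. Take $f$ from Fact \ref{heights}(2) for $w(X)$. Apply Lemma \ref{jets} with $l=0$, $f_0=f\circ w$ and $\mathcal M=\{1,w_1^k,\dots,w_{M'}^k\}$. Here $h(a)=0$. \endproof

\begin{fact}\label{degree}
For any homomorphism $\phi:\G^M\to\G^{\dim X}$ we have $\deg(\phi\circ[e]|_X)=\Pi\deg(\phi|_X)$, where a non-dominant map has degree $0$.
\end{fact}

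This follows from the formula of Sturmfels and Tevelev \cite{ST}, which expresses the degree as a weighted sum of lattice indices over maximal cones of the tropicalisation of $X$. These may be taken to be products of cones. Then $[e]$ preserves each of them and multiplies each index by $\Pi$.

The next result is a form of the Vojta--R\'emond inequality \cite{R,Di}. We prove the version we need, using Siegel's lemma in the spirit of \cite{Ha} and \cite{AMZ}.

\begin{prop}\label{Vojta}
Suppose $\psi|_X$ is generically finite and the weights are $P$-separated. Then each $\xi\in X(\Qb)$ is $P$-exceptional, for some choice of $L$, or satisfies $U(\xi)\lesssim h(w(\xi))+U$.
\end{prop}

\proof Let $s=\dim X$, which we may assume positive. Keep only $s$ coordinates of $\psi$, algebraically independent on $X$. By Fact \ref{degree} there are monomials $g_1,\dots,g_\Pi$ which are linearly independent over $\Qb(w)$ in $\Qb(X)$. For large $k$, the set
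$$\mathcal M=\{g_iw^\beta:1\leq i\leq\Pi,\ 0\leq\beta_1,\dots,\beta_s<k\}$$
consists of $k^s\Pi$ linearly independent functions of size at most $(s+1)k$. By the Hilbert polynomials of the $X_j$, the monomials of size at most $(s+2)k$ span a space of functions on $X$ of dimension at most $\frac12lk^s\Pi$, for an integer $l\lesssim1$.

Let $k$ be a large multiple of $l$, let $z$ be a coordinate in the $j$th block, and put $g=z^{ke_j/l}$. We seek a relation $\sum_{i=0}^lg^if_i=0$, with the $f_i$ in the span of $\mathcal M$ and not all zero. The points $\xi'$ with $h(\xi'_j)\leq H(X_j)$ for all $j$ are dense in $X$, so it is enough to impose the relation at $\frac12lk^s\Pi$ or fewer of them. Each gives a linear form of height at most $ckU$. Fact \ref{heights}(4) then provides $f_i$ satisfying the hypothesis of Lemma \ref{jets} with $A\leq2ckU$.

If $\xi$ is not exceptional, $g(\xi)$ is a root of $\sum a_iZ^i$, so $h(g(\xi))\leq h(a)+\log2$. Dividing by $k$ and letting $k\to\infty$, we obtain
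$$e_jh(z(\xi))/l\leq2cU+s\,h(w(\xi))+\sigma(s+1)U(\xi).$$
Sum over the $M$ coordinates and take $\sigma=1/(2lM(s+1))$. \endproof

\begin{cor}\label{Vcurves}
If, in addition, all the $X_j$ are curves then $U(\xi)\lesssim h(w(\xi))+U$ for every $\xi\in X(\Qb)$.
\end{cor}

\proof If $\xi$ is exceptional in the $j$th block then $e_jh(\xi_j)\lesssim U$, by Lemma \ref{curves}(1). Replace $X_j$ by $\{\xi_j\}$. This multiplies $U$ by at most $P$. Since $\psi$ is a homomorphism, it remains generically finite. After at most $r$ repetitions $\xi$ is not exceptional. \endproof

\section{The surface of quotients}

In this section $(C_1,C_2)$ is an admissible pair of curves in $\G^3$, defined over $\Qb$ and of degree at most $d$. Let $W_n$ be the image of $C_1\times C_2$ under $w=x^n/y$, and put $\eta_n=\mu(W_n)$. General tangent lines $\tau(x)$ and $\tau(y)$ are distinct, so $W_n$ is a surface. It does not change when the pair is replaced by $(a^{-1}C_1,a^{-n}C_2)$.

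We first look at the boundary of $W_n$. As in Smyth's paper \cite{Smy}, we use the fact that passing to a face of a polynomial cannot increase its Mahler measure.

\begin{lem}\label{faces}
Let $\pi:\G^3\to\G^2$ be a small surjective homomorphism.
\begin{enumerate}
\item If $\pi$ kills $u_q$, for a puncture $q$ of $C_2$, then $\mu\big(\pi(q)^{-1}[n]\pi(C_1)\big)\lesssim\eta_n$.
\item If $\pi$ kills $u_p$, for a puncture $p$ of $C_1$, then $\mu\big(\pi(p)^n\pi(C_2)^{-1}\big)\lesssim\eta_n$.
\end{enumerate}
Moreover, $\eta_n\gtrsim n$ for every $n\in\mathbb N$.
\end{lem}

\proof Let $\Gamma$ be the curve in (1) or (2), and let $D$ be the divisor $\overline C_1\times\{q\}$ or $\{p\}\times\overline C_2$, respectively. Up to a small automorphism of $\G^3$ and a small isogeny of $\G^2$, we may assume that $\pi$ is the projection to the first two coordinates and that $w_3$ vanishes along $D$.

Let $F$ be the equation of $W_n$, and let $\delta$ be the degree of $C_1\times C_2\to W_n$. Then $\delta\deg_{w_i}F$ is the degree of the map given by the other two coordinates of $w$. By Fact \ref{degree}, $\delta\deg F\lesssim n$. Hence $\delta\hh(F)\lesssim n\eta_n$.

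Let $G$ be the equation of $\Gamma$ and let $\nu$ be its multiplicity in $F(w_1,w_2,0)$. On the surface $F=0$ in $\G^2\times\mathbb A^1$, the valuation $\ord_D$ has centre $\Gamma\times\{0\}$, along which $w_3$ has order $\nu$. The formula for pushing forward a principal divisor \cite[Proposition 1.4]{Fu} gives
$$\delta\nu\geq\ord_D(w_3)\deg(D\to\Gamma).$$
In case (1), $\deg(D\to\Gamma)\deg G\geq n$, as one of $w_1,w_2$ is a non-constant $n$th power on $D$. In case (2), $\ord_D(w_3)\geq n$. Either way, $\delta\nu\deg G\geq n$. By Jensen's formula, $\nu\hh(G)\leq\hh(F(w_1,w_2,0))\leq\hh(F)$. Therefore
$$\mu(\Gamma)\leq\hh(G)/\deg G\leq\delta\hh(F)/n\lesssim\eta_n.$$

For the last claim, admissibility provides a $q$ such that $u_q$ and $\Lambda(C_1)$ span $\Q^3$. Then $\pi(C_1)$ in (1) is not a coset, and Fact \ref{heights}(3) applies to all its translates. \endproof

\begin{prop}\label{centre}
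If $n\geq P$ then there is $a\in\G^3(\Qb)$ with $nH(a^{-1}C_1)+H(a^{-n}C_2)\lesssim\eta_n$.
\end{prop}

\proof Write $\eta=\eta_n$. We first show that it is enough to find punctures $q,q'$ of $C_2$ with independent directions, and a small character $\chi\perp u_q,u_{q'}$, such that
\begin{equation}\label{meet}
\chi\text{ is non-constant on }C_1\quad\text{and}\quad h(\chi(q)/\chi(q'))\lesssim\eta.
\end{equation}
Choose small $\chi'\perp u_q$ and $\chi''\perp u_{q'}$ with $\chi,\chi',\chi''$ independent. After replacing the pair by a suitable $(a^{-1}C_1,a^{-n}C_2)$, we have $\chi(q)=\chi'(q)=\chi''(q')=1$. By Lemma \ref{faces}, the images of $C_1$ under $(\chi,\chi')$ and $(\chi,\chi'')$ both have $H\lesssim\eta/n$. By Lemma \ref{curves}(1), the infinitely many points of $C_1$ at which $\chi$ is a root of unity have height $\lesssim\eta/n$. So $H(C_1)\lesssim\eta/n$.

Next choose punctures $p,p'$ of $C_1$ whose directions span a plane other than $\Lambda(C_2)$. A non-trivial character orthogonal to this plane is non-constant on $C_2$. By Lemma \ref{curves}(2), the translating points in Lemma \ref{faces}(2) have height $\lesssim\eta$. The same argument now gives $H(C_2)\lesssim\eta$.

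If $\dim\Lambda(C_2)=2$ then \eqref{meet} holds for a character which is constant on $C_2$. If $\dim\Lambda(C_1)=2$ we argue in the same way, with the two curves treated in the opposite order. So assume both spaces have dimension three.

Choose punctures $q_1,q_2,q_3$ of $C_2$ with independent directions, and small non-trivial characters $\chi_i$ with $\chi_i\perp u_{q_j}$ for $j\neq i$. Let $\omega_i=d\chi_i/\chi_i$ on $\overline C_1$. The function $\omega_1/\omega_2$ is non-constant, so it has a zero $p\in\overline C_1$. We shall find $i$ such that
\begin{equation}\label{near}
h\big(\chi_i(p)^n/\chi_i(q_k)\big)\lesssim\eta\quad\text{for both }k\neq i,
\end{equation}
which gives \eqref{meet}. For $\{i,j,k\}=\{1,2,3\}$, put $\pi=(\chi_i,\chi_j)$, choose $\alpha$ with $\alpha^n=\pi(q_k)$, and let $X=\alpha^{-1}\pi(C_1)$. This curve is not a coset, and $H(X)\lesssim\eta/n$ by Lemma \ref{faces}.

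Case 1: Suppose $p$ is not a puncture. The orders of $\omega_1,\omega_2,\omega_3$ at $p$ are not all equal. Choose $i$ so that the order of $\omega_i$ differs from both of the others. If $F(z_1,z_2)$ is the equation of $X$ then
$$z_1\frac{\partial F}{\partial z_1}\,\omega_i+z_2\frac{\partial F}{\partial z_2}\,\omega_j=0.$$
So one of the partial derivatives vanishes at $\alpha^{-1}\pi(p)$. Neither vanishes on $X$, and \eqref{near} follows from Lemma \ref{curves}(1).

Case 2: Suppose $p$ is a puncture. As $\ord_p\omega_1>\ord_p\omega_2\geq-1$, we have $\chi_1\perp u_p$. Take $i=1$.

Subcase 2a: Suppose $u_p$ is not parallel to $u_{q_k}$. Then $p$ maps to a puncture of $X$, and \eqref{near} follows from Lemma \ref{curves}(2).

Subcase 2b: Suppose $u_p$ is parallel to $u_{q_k}$. Then $x^*=\alpha^{-1}\pi(p)$ is a point of $X$. Its $n$th power lies on $Y=\pi(p)^n\pi(C_2)^{-1}$, and $H(Y)\lesssim\eta$ by Lemma \ref{faces}(2). Corollary \ref{Vcurves}, for $X\times Y$ with weights $(n,1)$ and $\psi(x,y)=x/y$, gives $nh(x^*)\lesssim\eta$. This implies \eqref{near}. \endproof

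\begin{cor}\label{fibres}
If $n\geq P$ then the algebraic points $(x,y)\in C_1\times C_2$ with $h(x^n/y)\leq\eta_n/16$ lie in $P$ fibres of the two projections.
\end{cor}

\proof Use the weights $(n,1)$. By Proposition \ref{centre} we may assume $U\lesssim\eta_n$. By Corollary \ref{Vcurves}, the points in question satisfy $U(\xi)\leq P_1\eta_n$ for some $P_1\lesssim1$. They therefore violate the inequality of Proposition \ref{small} with $M=6$ and $\sigma=1/(32P_1)$. \endproof

\section{Proofs of the main results}

By Lemma \ref{reduce}, we may assume from now on that $(C_1,C_2)$ is admissible, and we may ignore exponents $n\leq P$. A \emph{solution} is a triple $(x,y,n)$ with $x\in C_1$, $y=x^n\in C_2$ and $n\geq P$. We do not assume $n\notin\mathcal N$, although this will follow.

The homomorphism $\pi$ of Lemma \ref{reduce} has fibres of size $\lesssim1$ on $C_1$. For parts (1) and (4) of Theorem \ref{main} we may therefore assume $N=3$. For fixed $n_1,\dots,n_m$, the existence of an admissible pair of degree at most $d$ with solutions $(x_i,y_i,n_i)$, the $x_i$ distinct, is a first-order statement. So for these two parts we may also work over $\Qb$.

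\proof[Proof of Theorem \ref{main}(1)] We may assume $T\geq P$. All exponents in this proof lie in $[T,2T]$. Corollary \ref{fibres} and Theorem \ref{Remond} show that, for each $n'$,
\begin{equation}\label{ball}
\text{the solutions with }h(x^{n'-n})\leq\eta_{n'}/16\text{ involve }\lesssim1\text{ points }x.
\end{equation}

Choose $\nu$ with $\eta=\eta_\nu$ least. By Proposition \ref{centre}, $C_1=aC_1'$ and $C_2=a^\nu C_2'$, where $TH(C_1')+H(C_2')\lesssim\eta$. Put $K_n=\eta+|n-\nu|h(a)$. If $a_n$ is given by Proposition \ref{centre} for the exponent $n$, then Lemma \ref{curves}(3) gives $Th(a/a_n)\lesssim\eta_n$ and $h(a^\nu/a_n^n)\lesssim\eta_n$. Hence $K_n\lesssim\eta_n$.

For a solution, put $x'=x/a$ and $y'=y/a^\nu$, so that
\begin{equation}\label{shift}
x'^{\,n}/y'=a^{\nu-n}.
\end{equation}
Corollary \ref{Vcurves} gives $Th(x')\lesssim K_n$, and so $h(x)\lesssim h(a)+K_n/T$.

For $K\in\{\eta,2\eta,4\eta,\dots\}$ let $I_K=\{n:K\leq K_n<2K\}$. Its diameter $\ell$ satisfies $\ell\leq T$ and $\ell h(a)\leq4K$. So $\ell h(x)\lesssim K\lesssim\eta_{n'}$ for every solution with $n\in I_K$ and every $n'\in I_K$. Cut $I_K$ into $P$ pieces of diameter at most $\ell/P$, and apply \eqref{ball} with one $n'$ from each. We find that $I_K$ contributes $\lesssim1$ points.

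It remains to show that $\lesssim1$ of the sets $I_K$ contain the exponent of a solution. Suppose not. Discard those with $K\leq P_2\eta$, where $2\leq P_2\lesssim1$ is to be chosen. On the others, $m=|n-\nu|$ satisfies $K/2\leq mh(a)<2K$. We can then pick three solutions, with the $n_i-\nu$ of the same sign, such that the six integers
$$En_i/m_i,\quad E/m_i\qquad(E=m_1m_2m_3)$$
are $P$-separated. Indeed, as $T\leq n_i\leq2T$, each choice rules out only $O(\log P)$ values of $K$.

Use these integers as weights on $(C_1'\times C_2')^3$. Let $\psi=(v_1/v_2,v_1/v_3)$, where $v_i$ is the quotient of the two points in the $i$th pair. By \eqref{shift}, the point $\xi=(x_i',y_i')_i$ has $w(\xi)=1$.

The map $\psi$ is generically finite. Otherwise three general planes $\tau(x)+\tau(y)$ would share a line. These planes are not all equal, so one fixed line would lie in every general plane. Modulo this line, general $\tau(x)$ and $\tau(y)$ would be non-zero and equal, hence constant. Then $\Lambda(C_1)+\Lambda(C_2)$ would be a plane.

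Corollary \ref{Vcurves} now gives $Eh(a)\lesssim U(\xi)\lesssim\sum_iE\eta/m_i$. So $m_ih(a)\lesssim\eta$ for some $i$, which is a contradiction when $P_2$ is large enough. \endproof

For part (2) we need a lemma in differential algebra. Suppose $C_1$ and $C_2$ are not both defined over $\Qb$, and let $t$ be a transcendental element of the least field of definition of the pair. Extend $t$ to a transcendence basis of $\C$ over $\Q$, and let $\partial=\partial/\partial t$ and $k=\ker\partial$. Then $\td(\C/k)=1$ and the pair is not defined over $k$.

\begin{lem}\label{Ax}
Let $Z\subseteq C_1\times C_2\times\G$ be a variety on which none of the three projections $x,y,\lambda$ is constant. Then $\partial$ has no extension to a derivation of $E=\C(Z)$ satisfying
\begin{equation}\label{ode}
\partial\lambda=0,\qquad\partial y_i/y_i=\lambda\,\partial x_i/x_i\quad\text{for all }i.
\end{equation}
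\end{lem}

\proof Suppose it has one. Let $k'$ be its kernel, let $E_0$ be the algebraic closure of $\C k'$ in $E$, and let $\delta=\td(E/E_0)\leq2$. The field $E_0$ is stable under $\partial$, so $\partial$ acts on $\Omega_{E/E_0}$ by $f\,dg\mapsto\partial f\,dg+f\,d(\partial g)$. This action kills the forms $\omega_i=dy_i/y_i-\lambda\,dx_i/x_i$. The space of $E$-linear relations among them is therefore stable under $\partial$, and so has a basis over $k'$. Hence the $\omega_i$ span an $E_0$-space of dimension at most $\delta$.

Take residues along the divisorial valuations $v$ of $E/E_0$. The vectors $v(y)-\lambda v(x)$ then span a space of dimension at most $\delta$. If $\delta=2$, they span $\Lambda(C_1)+\Lambda(C_2)$, which has dimension at least $3$. If $\delta=1$, the $v(x)$ span $\Lambda(C_1)$ or the $v(y)$ span $\Lambda(C_2)$. Since $\lambda$ is transcendental, our vectors then span a space of dimension at least $2$. So $\delta=0$.

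It follows that $\td(E/k')=1$. Then \eqref{ode} says that $dy_i/y_i=\lambda\,dx_i/x_i$ in the one-variable function field $k'(t,x,y)$ over $k'$. Residues of logarithmic differentials are integers and $\lambda\notin\Q$, so $x_i$ and $y_i$ have no zeros or poles. Thus $\partial x=\partial y=0$. But $x$ and $y$ are generic points of $C_1$ and $C_2$ over $\C$. The ideals of both curves are therefore stable under the action of $\partial$ on coefficients, and both curves are defined over $k$. This is impossible. \endproof

\proof[Proof of Theorem \ref{main}(2)] A curve which is not defined over $\Qb$ has a projection to two coordinates which is not defined over $\Qb$. So we may project to at most six coordinates, keeping this property and admissibility. We shall cover the solutions for the projected pair by $\lesssim1$ varieties, on each of which $x$, $y$ or $\lambda$ is constant. Each of these accounts for $\lesssim1$ points of $S$, by B\'ezout's theorem, Theorem \ref{Remond} or part (1), respectively.

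Let $Z$ be as in Lemma \ref{Ax}, of degree $\lesssim1$, and write $z=(x,y,\lambda)$. Choose $\operatorname{codim}Z$ polynomials $G_j$ of degree $\lesssim1$ which vanish on $Z$ and have independent differentials at its generic point. The extensions of $\partial$ to $\C(Z)$ correspond to the solutions $(\partial z_i)$ of the linear system
$$G_j^\partial(z)+\sum_i\frac{\partial G_j}{\partial z_i}(z)\,\partial z_i=0,$$
where $G_j^\partial$ is obtained by differentiating the coefficients. Add the equations \eqref{ode}. By Lemma \ref{Ax}, the resulting system is inconsistent at the generic point of $Z$. It is consistent at each solution $(x,y,n)\in Z$, as one sees by applying $\partial$ to that point. So some minor of the augmented matrix vanishes at all the solutions on $Z$, but not on $Z$.

By B\'ezout's theorem, these solutions lie on $\lesssim1$ proper subvarieties of $Z$, of degree $\lesssim1$. Starting from $C_1\times C_2\times\G$, three such steps give the required cover. \endproof

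From here on we write $H_i=H(C_i)$.

\proof[Proof of Theorem \ref{effective} and Theorem \ref{main}(3)] The conjugates of $x$ over $K$ give solutions with the same $n$, so the proof of part (1) yields $[K(x):K]\lesssim1$. With $\pi$ as in Lemma \ref{reduce}, Corollary \ref{Vcurves} gives $h(\pi(x))\lesssim H_1+H_2/n$. Lemma \ref{curves}(1), applied to the image of $C_1$ under $(\pi,x_i)$, gives the same bound for $h(x_i)$.

Suppose $x$ is not torsion. We may assume $n\geq H_2$. Let each occurrence of $\Theta$ stand for a quantity $\exp(P[K:\Q]H_1)$. There is a homomorphism to $\G^2$, involving at most three coordinates and with exponents in $\{0,\pm1\}$, such that the image $z$ of $x$ is not torsion and the image of $C_2$ is a curve which is not a coset. Let $F$ be the equation of this curve, so that $h(F)\lesssim H_2$ and $F(z^n)=0$.

There is a place $v$ of $K(z)$ with $\max_i\log|z_i|_v\geq1/\Theta$ which is infinite or has residue field of size at most $\Theta$. Indeed, any finite place at which $z$ is not integral will do, because $h(z)\lesssim H_1$. If there is none, Dobrowolski's bound $h(z)\gg[\Q(z):\Q]^{-2}$ \cite{Do} supplies an infinite place.

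If $n\geq\Theta H_2$, we may apply \cite[Lemma 1]{BH} to the zero $z^n$ of $F$. It gives a small non-trivial character $\chi$ and a number $\alpha\neq0$ with
$$\log|\chi(z)^n-\alpha|_v\leq-n/\Theta.$$
The proof there constructs $\alpha$ as a root of a polynomial of degree $\lesssim1$ whose non-zero coefficients are coefficients of $F$. So $[K(\alpha):K]\lesssim1$ and $h(\alpha)\lesssim H_2$.

If $\chi(z)^n=\alpha$ then $nh(z)\lesssim H_2$ by Lemma \ref{curves}(1), and so $n\leq\Theta H_2$. Otherwise we use linear forms in logarithms \cite{BW,Y}. For $\beta,\alpha$ non-zero in a field of degree $D$, with $\beta^n\neq\alpha$, these give
$$\log|\beta^n-\alpha|_v\geq-(2D)^cq_v(1+h(\beta))(1+h(\alpha))\log(2n),$$
where $q_v$ is the size of the residue field, or $1$ if $v$ is infinite. Hence $n/\log(2n)\leq\Theta H_2$. In every case $\log n\lesssim[K:\Q]H_1+\log H_2$.

Part (3) follows by summing part (1) over dyadic ranges, since $C_1$ has $\lesssim1$ torsion points by Theorem \ref{Remond}. \endproof

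We turn to part (4), with $N=3$ and everything defined over $\Qb$. Now ``bounded'' and $O(\cdot)$ refer to computable functions of $d$. We use the following standard consequence of effective elimination theory.

\begin{fact}\label{elim}
Let $V\geq1$. Suppose a subset of a torus is defined by a first-order formula of bounded length, with parameters of height $O(V)$. Then each component of its closure has bounded degree and $H=O(V)$, and is defined over an extension of bounded degree of the field generated by the parameters. Conversely, a variety of bounded degree with $H=O(V)$, in a torus of bounded dimension, is cut out over its field of definition by boundedly many polynomials of bounded degree and height $O(V)$.
\end{fact}

\begin{lem}\label{scales}
There are bounded $m_0$ and $R_0$ with the following property. Let $(C,C')$ be an admissible pair in $\G^3$ of degree at most $d$. For $i\leq m_0$, let $z_i\in C$ be distinct, and let $z_i'\in C'$ and $\rho_i\in\Q_{>0}$ satisfy $z_i=z_i'^{\,\rho_i}$ modulo torsion. If $1,\rho_1,\dots,\rho_{m_0}$ are $R_0$-separated then $H(C)\leq R_0V$, where $V=\max_i(1,\rho_iH(C'))$.
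\end{lem}

\proof Let $m$ exceed the dimension of the family of all curves of degree at most $d$ in $\G^3$, and put $m_0=m+d^2$. We show that among any $m$ of the $z_i$, say the first $m$, one has height $O(V)$. Then $d^2+1$ of them do. These determine $C$, so Fact \ref{elim} gives the result.

Let $k=\dim\Lambda(C')-1$. The tuple $z=(z_1,\dots,z_m)$ lies on a variety $X$ of bounded degree with $H(X)=O(V)$ and $\dim X<km$. If $k=2$, use the set of tuples lying on a common curve of degree at most $d$. If $k=1$, some small character $\chi$ is constant on $C'$ but not on $C$, and $h(\chi(z_i))=O(V)$. Then use the set of tuples $(v_i)$, with $\chi(v_i)=\chi(z_i)$, which lie on a common curve of degree at most $d$ on which $\chi$ is non-constant.

For $I\subseteq\{1,\dots,m\}$, let $X_I$ be the projection of $X$ to the factors in $I$. Take $J$ minimal with $\dim X_J<k|J|$. We claim that $\psi=(v_i/v_i')_{i\in J}$ is generically finite on $X_J\times C'^J$. Let $\mathcal T$ be the logarithmic tangent space at a general point of $X_J$. For $I\subseteq J$,
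$$\dim\big(\mathcal T\cap(\C^3)^I\big)=\dim X_J-\dim X_{J\setminus I}\leq k|I|.$$
So $\Lambda(C')^I$ has dimension at least $|I|$ modulo $\mathcal T$. By Rado's theorem on independent transversals \cite{Ra}, we can choose tangent lines of $C'$, one in each factor, which are independent modulo $\mathcal T$. This proves the claim.

Apply Proposition \ref{Vojta} with weight $E$ on $X_J$ and weight $E\rho_i$ on the $i$th copy of $C'$, where $E$ is a common denominator. We have $U=O(EV)$, and $w$ is torsion at our point. If the point is not exceptional then $h(z_i)=O(V)$ for $i\in J$. If it is exceptional in the $i$th copy of $C'$ then $h(z_i)=\rho_ih(z_i')=O(V)$, by Lemma \ref{curves}(1). Otherwise a polynomial of bounded degree and height $O(V)$ vanishes at $z$ but not on $X$. We then replace $X$ by a component through $z$ of the intersection and begin again. This happens at most $3m$ times, so a bounded $R_0$ serves for all the steps. \endproof

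\proof[Proof of Theorem \ref{main}(4)] Let $R>R_0$ and $m_1\geq m_0$ be bounded numbers, to be chosen later. The implied constants below will not depend on them. Suppose $|S|$ is large enough in terms of $d$, $R$ and $m_1$. By part (1) and Theorem \ref{Remond}, there are $m_1$ solutions with distinct $x_i$ and distinct $y_i$, such that $1,n_1,\dots,n_{m_1}$ are $R$-separated, and either all $n_i\leq H_2/(RH_1)$ or all $n_i\geq RH_2/H_1$.

The first alternative contradicts Lemma \ref{scales} with $C=C_2$ and $\rho_i=n_i$. In the second, the lemma with $C=C_1$ and $\rho_i=1/n_i$ gives $H_1\leq R_0$. With Corollary \ref{Vcurves} we obtain
$$H_1=O(1),\qquad H_2=O(n_i/R),\qquad h(x_i)=O(1),\qquad h(y_i)=O(n_i).$$

Step 1: We set up a descent. Take equations for $C_1$ and $C_2$ as in Fact \ref{elim}, each with a coefficient equal to $1$. List their non-zero coefficients as tuples $b$ and $b'$, so that $h(b)=O(1)$ and $h(b')=O(H_2)$. Replacing these by $\beta$ and $\beta'$ gives sets $C(\beta)$ and $C'(\beta')$. Let $\mathcal B$ consist of those $\beta$ for which $C(\beta)$ is an irreducible curve of degree at most $d$ with $\Lambda(C(\beta))=\Lambda(C_1)$. Define $\mathcal B'$ likewise, using $C_2$. Both sets are defined by formulas of bounded length without parameters.

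Let $m$ be one more than the length of $b$. For $m$ of our solutions, put $\xi_0=(b,x_1,\dots,x_m)$ and $\xi_i=(b',y_i)$, and let $n_0=1$. Suppose we have closed sets $Y_j\ni\xi_j$, for $0\leq j\leq m$, defined over a field of bounded degree by polynomials of bounded degree and height $O(n_j)$. Initially they are the whole tori. Suppose also that
\begin{equation}\label{full}
\{b\}\times C_1^m\subseteq Y_0.
\end{equation}
Form the union of those sets $\{\beta\}\times C(\beta)^m$, with $\beta\in\mathcal B$, which lie in $Y_0$. Let $X_0$ be a component through $\xi_0$ of its closure. For $i\geq1$, let $X_i$ be a component through $\xi_i$ of the closure of $\{(\beta',v')\in Y_i:\beta'\in\mathcal B',\ v'\in C'(\beta')\}$. The $X_j$ have bounded degree and $H(X_j)=O(n_j)$, and they are defined over a field $L$ of bounded degree.

Give $X_j$ the weight $E/n_j$, where $E=n_1\cdots n_m$. Then $U(\xi)=O(E)$. We shall show that $\xi$ is $Q$-exceptional over $L$ for a bounded $Q$, once $R$ is large enough. We can then cut one of the $X_j$ by the resulting polynomial, obtain new sets $Y_j$, and repeat. The total dimension drops each time, so we reach a contradiction after boundedly many steps.

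The bounds at all these steps are known in advance. By Northcott's theorem, the equations of every $Y_0$ that can arise belong, up to scalars, to a fixed list of bounded length. A polynomial on the list which is non-zero on $\{b\}\times C_1^m$ vanishes at only $O(m_1^{m-1})$ of the tuples $\xi_0$ formed from our solutions. For $m_1$ large enough we can therefore choose the $m$ solutions, at the outset, so that \eqref{full} holds at every step.

Step 2: We bound an essential minimum from below. Write the generic points of $X_0$ and $X_i$ as $(\beta,v_1,\dots,v_m)$ and $(\beta_i',v_i')$. The sets $C(\beta)^m$ are irreducible, so the $v_i$ are independent generic points of $C(\beta)$. Let $w$ have the coordinates $w_i=v_i^E/v_i'^{\,E/n_i}$ and $\beta_i'^{\,E/n_i}$, for $1\leq i\leq m$, and let $W=w(X)$. We claim that
\begin{equation}\label{lower}
E=O(\mu(W)+1).
\end{equation}

Let $F_j$ be the algebraic closure of $\Qb(\beta_1',\dots,\beta_m',w_1,\dots,w_j)$. By the choice of $m$, there is $j<m$ with $\td(\beta/F_j)=\td(\beta/F_{j+1})$. So $w_{j+1}$ has the same locus over $F_j$ as over the algebraic closure of $F_j(\beta)$. Over the latter field, $(v_{j+1},v'_{j+1})$ is generic in the product of $C(\beta)$ with either $C'(\beta'_{j+1})$ or a point.

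In the first case put $z=w_{j+1}$ and $n=n_{j+1}$. The locus of $z$ over $F_j$ is then $[E/n]W_n$, for an admissible pair of degree at most $d$. In the second case let $z$ consist of two coordinates of $w_{j+1}$ which are independent on $\Lambda(C_1)$. Its locus is then $[E]C''$, for a plane curve $C''$ of degree at most $d$ which is not a coset. Call hypersurfaces of these two forms \emph{large}. For fixed $E$ and $n$ this is a first-order condition. A large hypersurface over $\Qb$ has $\mu\gtrsim E$, by Lemma \ref{faces} and Fact \ref{heights}(3).

Choose a transcendence basis $t$ of $F_j$ among the coordinates of $w$, and let $\Phi(t,z)$ be the irreducible relation over $\Qb$. The components of $\Phi(t,\cdot)=0$ are conjugate, so all are large. We may specialise $t$ to a torsion point $\zeta$ so that this persists, the degree in $z$ does not drop, and no variable divides $\Phi(\zeta,\cdot)$. Two applications of Fact \ref{heights}(1) give
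$$E\deg_z\Phi\lesssim\hh(\Phi(\zeta,\cdot))\leq\hh(\Phi)+O(\deg\Phi)=O\big((\mu(W)+1)\deg\Phi\big).$$

It remains to check that $\deg\Phi=O(\deg_z\Phi)$. Choose a transcendence basis $t'$ of $\Qb(X)$ over $\Qb(t,z)$ among the coordinates of $[e]$, and let $\delta=[\Qb(X):\Qb(t,z,t')]$. If a variable $u$ occurs in $\Phi$, then $\delta\deg_u\Phi$ is the degree on $X$ of the map given by $(t,z,t')$ with $u$ omitted. By Fact \ref{degree}, this is $\Pi$ times a bounded positive integer. So the non-zero partial degrees of $\Phi$ have bounded ratios, and \eqref{lower} follows.

Step 3: We have $h(w(\xi))=O(\sum_iEH_2/n_i)=O(E/R)$. If $\xi$ is not $Q$-exceptional, Proposition \ref{small} and \eqref{lower} give $E=O(E/R+\sigma E+1)$. As $E\geq R$, this is false once $1/\sigma$ and $R$ exceed a bounded number. Fix such a $\sigma$ at each step. This determines $Q$, and we take $R$ larger than all the values of $Q$ that occur. Then $\xi$ is exceptional at every step, as required. \endproof

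\end{document}
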